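# A single-bond rigidity transition on Bethe lattices and random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Central-force rigidity percolation is solved on diluted random regular graphs and on Erdős–Rényi graphs, in every dimension $d\ge2$ and with no rigid border. With probability tending to one, a single bond takes the largest rigid cluster from at most three sites to an explicit positive fraction of all sites. It is the bond with which the $(d+1)$-core first meets Maxwell's count. We also prove that a random $z$-regular graph is rigid precisely when $z\ge2d$. The main tool is deterministic: a stressed network with few short loops has few floppy modes.

## I. Introduction

Moukarzel, Duxbury and Leath [1] solved the propagation of rigidity from a rigid border into a tree and found a first-order jump. The finite counterpart of a Bethe lattice is a random regular graph, which has no border and must become rigid by itself. A free-energy argument [2] predicted that this happens at a higher bond density. For Erdős–Rényi graphs in the plane, the transition was proved using Laman's theorem [3,4].

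Laman's criterion fails for $d\ge3$. The strongest result there is due to Peled [5]. He located the threshold for stress in Erdős–Rényi graphs and computed the rank of the rigidity matrix up to $o(n)$, also for regular graphs and other degree laws. Above threshold he found a giant set of sites whose mutual distances are fixed by the whole network. As he points out, this does not give a giant rigid subnetwork. Four conjectures remained:

* Above threshold, the $(d+1)$-core, with the sites successively attached to it by $d$ bonds, is rigid (Lew, Nevo, Peled and Raz [6]).
* A random $z$-regular graph is rigid for $z\ge2d$ (Krivelevich, Lew and Michaeli [7]). For $d\ge3$, known sufficient conditions include $z\ge501d$ [8] and $z\ge d(d+1)$ [9].
* Almost every graph with minimum degree at least $d+1$ and $dn-d(d+1)/2$ bonds is rigid (Gruda and Peled [10]).
* Below threshold, no distance between non-adjacent sites is fixed (Peled [5]).

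We prove all four, and we identify the individual bond at which the transition occurs.

Section II fixes the models and notation. Section III treats arbitrary tree-like networks, then random networks with prescribed degrees, and then diluted lattices, for which the main result is Theorem 3. Section IV describes the mechanism and relates it to earlier theories. Section V lists the conclusions.

## II. The networks and the counting variables

Fix $d\ge2$ and put $\gamma=d(d+1)/2$. A *network* is a finite simple graph whose bonds are bars and whose sites are joints at generic positions $r_v\in\mathbb R^d$. Generic means that the coordinates are algebraically independent. In the notation of [1], $g=d$ and $b=1$.

A *motion* $u$ and a *stress* $\omega$ are solutions of, respectively,
$$(r_v-r_w)\cdot(u_v-u_w)=0\ \text{ for each bond }vw,\qquad \sum_{w\sim v}\omega_{vw}(r_v-r_w)=0\ \text{ for each site }v. \tag{1}$$
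We write these as $R(r)u=0$ and $R(r)^T\omega=0$. With $n$ sites and $m$ bonds, the dimensions $f$ and $s$ of the two solution spaces satisfy
$$f=dn-m+s. \tag{2}$$
The *rank* is $m-s$. A network with $n\ge d$ is *rigid* if it has only the $\gamma$ Euclidean motions [11]. A smaller one is rigid if it is complete. Two sites are *linked* if every motion preserves their distance to first order. The *backbone* consists of the bonds that carry some stress, together with their ends. These are the bonds whose deletion preserves the rank.

Two consequences of genericity are used throughout. A motion that vanishes at $d$ neighbours of a site vanishes at that site. A nonempty backbone has minimum degree at least $d+1$.

The *core* $C$ is what remains after repeatedly deleting sites of degree at most $d$. It contains the backbone. The *extended core* $\widehat C$ is obtained from $C$ by repeatedly adding sites with at least $d$ neighbours already present. For a set of sites $U$, let $e(U)$ count the bonds inside it and $\partial U$ the bonds leaving it. Put
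$$\operatorname{ex}(U)=e(U)-d|U|,\qquad X=\operatorname{ex}(C)+\gamma .$$

For finite $z$, take a uniformly random $z$-regular graph on $n$ sites and insert its bonds in random order. For $z=\infty$, do the same with the complete graph. After $m$ insertions we have a network $G_m$, with associated $C_m$, $\widehat C_m$ and $X_m$. Its mean degree is $c=2m/n$, and for finite $z$ its bond concentration is $p=c/z$.

Let $B_\lambda\sim\mathrm{Bin}(z,\lambda/z)$ and $B'_\lambda\sim\mathrm{Bin}(z-1,\lambda/z)$. Both are Poisson with mean $\lambda$ when $z=\infty$. The branch recursion of [1], for bond dilution, becomes
$$\lambda=c\,\pi(\lambda),\qquad \pi(\lambda)=\mathbb P(B'_\lambda\ge d). \tag{3}$$
Let $\lambda(c)$ be its largest solution, and set $P_\infty(c)=\mathbb P(B_{\lambda(c)}\ge d)$. We write "a.a.s." for "with probability tending to one as $n\to\infty$".

## III. Tree-like networks and diluted Bethe lattices

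### A. Stressed networks with few short loops

**Theorem 1.** *For every $\varepsilon>0$ there is an $\ell=\ell(d,\varepsilon)$ with the following property. Suppose that all $n$ sites of a network belong to its backbone, and that at most $n/\ell$ of them lie on cycles of length at most $\ell$. Then $f\le\varepsilon n$.*

Bounding $f$ through a local limit follows [5,12]. The additional ingredient is that a stress imposes a second equation on every motion. That identity is the infinitesimal form of an observation of Connelly [13]. The end of the proof is related to Salez's analysis of eigenvectors on trees [14].

*The second equation.* The rank of $R$ is constant near a generic $r$. For any $q$, a stress $\omega$ therefore extends to a smooth family $\omega(t)$ of stresses of $r+tq$. Differentiating gives $R(q)^T\omega+R(r)^T\omega'(0)=0$. Pair this with a motion $u$ and use $R(q)u=R(u)q$. Since $q$ is arbitrary, $R(u)^T\omega=0$.

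At each site $v$ choose a stress that is nonzero there. Set $a_{vw}=\omega_{vw}$ for neighbours $w$, set $a_{vv}=-\sum_w\omega_{vw}$, and normalize this row to unit length. Then
$$\sum_w a_{vw}=0,\qquad \sum_w a_{vw}r_w=0,\qquad \sum_w a_{vw}u_w=0\ \text{ for every motion }u. \tag{4}$$

*Passage to a tree.* Suppose that for some $\varepsilon$ there is a counterexample for every $\ell$. Keep a maximal stress-free set of bonds and, for each site, one further bond that puts that site in the backbone. This preserves $f$ and leaves at most $(d+1)n$ bonds. Choose the positions independently and uniformly in $[0,1]^d$. They are almost surely generic.

Pin, by imposing $u_v=0$, the sites on short cycles and the sites of degree above a large constant $\Delta$. For large $\ell$ this removes at most $\varepsilon n/2$ dimensions. Split each pinned site into pinned leaves, one for each bond to an unpinned site. The resulting graph has girth above $\ell$, degrees at most $\Delta$, and at most $(\Delta+1)n$ sites.

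Root it at a uniform site $o$ and mark it with $r$, $a$ and the pins. By compactness, a subsequence converges locally to a random marked tree. This limit obeys the mass-transport principle [15]: under any rule that does not refer to the root, the expected masses sent and received by $o$ are equal. The positions of an unpinned root and its neighbours are still independent and uniform. So almost surely every unpinned site and its neighbours are in general position.

Let $L$ be the operator whose rows are the pinning equations, the bar equations, and the last equation of (4) at unpinned sites. It has finite range, and $\|L\|^2<b$ for a constant $b$. On the finite graphs,
$$\dim\ker L\le\operatorname{Tr}(1-L^*L/b)^j\quad\text{for every }j.$$
Divide by the number of sites, pass to the local limit, and let $j\to\infty$. The powers converge strongly to the projection onto $\ker L$. Hence, with positive probability, $L$ has a nonzero square-summable null vector on the tree. We show that this is impossible.

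*The moving sites.* Let $Y$ be the set of sites at which some square-summable null vector is nonzero. A site $v\in Y$ has at most $d-1$ neighbours outside $Y$. By (4) and general position, row $v$ of $a$ has at least $d+2$ nonzero entries. Therefore
$$\text{each }v\in Y\text{ has at least two neighbours }w\in Y\text{ with }a_{vw}\ne0. \tag{5}$$

Let $A=(a_{vw})_{v,w\in Y}$ act on $\ell^2(Y)$. Let $P$ and $P'$ be the projections onto $\ker A$ and $\ker A^*$. Each coordinate of a null vector of $L$ lies in $\ker A$, so $P_{vv}>0$ for all $v\in Y$.

By mass transport, $(A^*A)^j$ and $(AA^*)^j$ have the same expected diagonal entry at $o$, counted on the event $o\in Y$. Approximating the projections by powers as above gives
$$\mathbb E[P'_{oo};\,o\in Y]=\mathbb E[P_{oo};\,o\in Y]>0.$$
So with positive probability there is a nonzero $\psi\in\ker A^*$.

For $\phi\in\ker A$, define a current on the bonds inside $Y$ by
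$$J(v,w)=\psi_va_{vw}\phi_w-\psi_wa_{wv}\phi_v .$$
It is antisymmetric and absolutely summable. Its divergence at $v$ is $\psi_v(A\phi)_v-\phi_v(A^*\psi)_v=0$. Summing the divergence over one side of a bond of the forest shows that $J=0$. Since $\phi$ was arbitrary,
$$\psi_va_{vw}\,P\delta_w=\psi_wa_{wv}\,P\delta_v .$$

Thus if $\psi_v\ne0$ and $w$ is as in (5), then $\psi_w\ne0$ and $P\delta_w$ is parallel to $P\delta_v$. By (5) this step can be repeated forever without backtracking. Group the sites of $Y$ into classes by the line spanned by $P\delta_v$. We have shown that some class is infinite.

For $v,w$ in one class, $P_{vw}^2=P_{vv}P_{ww}$. Since $\sum_wP_{vw}^2=P_{vv}$, the sum of $P_{ww}$ over a class is at most one. Let each site of $Y$ send mass $P_{ww}$ to each $w$ in its class. No site sends more than one, but sites in an infinite class receive infinite mass. This contradicts mass transport. ∎

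For example, every graph of maximum degree at most $2d-1$ and sufficiently large girth is free of stress. Indeed, by (2), a backbone with $k$ sites would have $f\ge k/2$.

### B. Random networks with prescribed degrees

Let $G$ be uniform among simple graphs with given degrees $D_v\ge d+1$. Assume that $\sum_v2^{D_v}=O(n)$ and that the empirical degree law converges to that of a variable $D$ with mean $\mu$. Define
$$\Phi(x)=\mathbb E\big(\mathrm{Bin}(D,x)-d\big)_+-\tfrac12\mu x^2,\qquad \Phi^*=\max\{\Phi(0),\Phi(1)\}=\max\{0,\tfrac\mu2-d\}.$$
Throughout this subsection $D$ is assumed *admissible*, meaning that
$$\Phi(x)<\Phi^*\ \text{ for }0<x<1,\qquad \Phi''(1)=d(d+1)\,\mathbb P(D=d+1)-\mu<0. \tag{6}$$

**Theorem 2.** *If $m\ge dn-\gamma+2$, then $G$ is a.a.s. rigid. If $D$ gives positive probability to two consecutive integers, then $m\ge dn-\gamma$ suffices.*

We generate $G$ by pairing its $S=2m$ half-bonds at random. The pairing is simple with probability bounded away from zero [16]. Locally it converges to a branching process, so only $o(n)$ sites lie on cycles of any fixed length. Its degrees lie between $3$ and $O(\log n)$, so it is a.a.s. an expander [17]: for some constant $\alpha>0$,
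$$\partial U\ge\alpha\min(|U|,n-|U|)\quad\text{for all }U. \tag{7}$$

*Small sets*

**Lemma 1.** *For some $\delta>0$:*

*(a) A.a.s. $e(U)\le1.1|U|$ whenever $|U|\le\delta n$. This needs only $\sum_v2^{D_v}=O(n)$ and $m=\Theta(n)$.*

*(b) With probability $1-O(1/n)$, every set $W$ of at most $\delta n$ sites, each with at most $d-1$ neighbours outside $W$, induces a disjoint union of cycles.*

*Proof.* Let $\sum_v2^{D_v}\le Mn$. There are at most $(Mn)^k/k!$ ways to choose $k$ sites and a set of half-bonds at each. Any $j$ specified pairs occur with probability at most $(S-2j)^{-j}$.

For (a), take $j=\lfloor1.1k\rfloor+1$. The chosen half-bonds have at most $(2j)^j$ pairings. The expected number of violating $k$-sets is thus at most $[M'(k/n)^{0.1}]^k$ for a constant $M'$. For small $\delta$, the sum over $k\le\delta n$ is $o(1)$.

In (b), each site has at least two neighbours in $W$, and one with exactly two has degree $d+1$. A component that is not a cycle consists of $k$ branch sites joined by $k+t$ paths, where $1\le k\le2t$. It has at most $\eta m$ bonds, where $\eta\to0$ as $\delta\to0$.

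Each interior site of a path contributes to the first moment a factor of at most
$$\frac{d(d+1)\,\#\{v:D_v=d+1\}}{(1-\eta)S}.$$
By (6), this is below a constant $\theta<1$ when $\eta$ is small. Summing over path lengths, the expected number of such components is at most
$$\sum_{1\le t\le\eta m}\ \sum_{k\le2t}\frac{(Mn)^k}{k!}\left[\frac{6t}{(1-\theta)(1-\eta)S}\right]^{k+t}\le\sum_{1\le t\le\eta m}\left(\frac{M''t}{n}\right)^t .$$
The constant $M''$ does not depend on small $\eta$, so the sum is $O(1/n)$. ∎

**Lemma 2.** *If the property in (b) holds, every set $W$ of at most $\delta n$ sites meets at least $d|W|$ bonds. If that in (a) also holds, no nonzero motion is supported on at most $\delta n/d$ sites.*

*Proof.* In a minimal counterexample to the first claim, each site has at most $d-1$ outside neighbours, since otherwise it could be dropped. By (b), $W$ induces cycles of sites of degree $d+1$. It then meets exactly $d|W|$ bonds, a contradiction.

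The support of a motion also satisfies the hypothesis of (b). Let $v_1,\dots,v_k$ be one of its cycles, with positions $r_i$. The velocity of $v_i$ is a nonzero multiple of the cross product $\nu_i$ of its $d-1$ outside bond vectors. Multiplying the bar equations around the cycle gives
$$\prod_i\nu_i\cdot(r_i-r_{i+1})=\prod_i\nu_i\cdot(r_{i-1}-r_i).$$
By genericity this is a polynomial identity.

Some outside site $w$ is adjacent to exactly one site of the cycle, say $v_1$. Otherwise at most $(d+1)k/2$ sites would span $dk$ bonds, contrary to (a). Setting $r_w=r_2$ makes the left side vanish but not the right side, a contradiction. ∎

*Large sets*

**Lemma 3.** *For every $\varepsilon>0$ there is an $\varepsilon'>0$ such that a.a.s. every $U$ with $\operatorname{ex}(U)\ge(\Phi^*-\varepsilon')n$ has $|U|\le\varepsilon n$ or $|U|\ge(1-\varepsilon)n$.*

Variational formulas for the maximum of $\operatorname{ex}$ are known from graph orientation [18]. We need a perturbed bound, which we derive by the Hamilton–Jacobi method of mean-field theory [19].

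*Proof.* Choose at random $i$ disjoint pairs of half-bonds as bonds, and $j$ further half-bonds as *anchors*. Put
$$Z_{ij}=\max_U\{e(U)+\#(\text{anchors in }U)-d|U|\}.$$
The function maximized is supermodular. It therefore has a largest maximizer $K$, which can only grow as bonds are added. A new bond raises $Z$ by one exactly when both its ends lie in $K$. By exchangeability, the expected gain from one more bond is nondecreasing in $i$.

Let $\xi$ be the fraction of unused half-bonds that lie in $K$ at stage $(i,j)$. Then
$$\mathbb E(Z_{ij}-Z_{i-k,j})\le k\,\mathbb E\xi^2,\qquad \mathbb E\big(Z_{i,j+k}-Z_{ij}\mid\text{stage }(i,j)\big)\ge k\xi . \tag{8}$$
The second inequality uses $K$ as a trial set.

Each bond or anchor changes $Z$ by at most one, so Azuma's inequality gives $\mathbb E|Z-\mathbb EZ|=O(\sqrt n)$. Along any subsequence we may pass to a further one on which $\mathbb EZ_{ij}/S$ converges uniformly to a Lipschitz function $F(t,h)$, where $t=2i/S$ and $h=j/S$. With no bonds the sites decouple, so $F(0,h)=\Phi(h)/\mu+h^2/2$.

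Fix $0<\eta<1/2$, $0<t_1<1-\eta$ and $\kappa>0$, and let
$$\varphi=\frac{(h-\eta/2)^2}{2(1-\eta-t)},\qquad \chi=\varphi+\kappa t-\kappa\log(1-t-h).$$
Note that $\partial_t\varphi=\frac12(\partial_h\varphi)^2$. The function $F-\chi$ attains its maximum on $\{0\le t\le t_1,\ h\ge0,\ t+h<1\}$.

Suppose that it does so at a point with $t>0$. Compare this point with points of slightly larger $h$. By (8) and concentration, $\xi\le\partial_h\chi+o(1)$ in probability there. Comparison with slightly smaller $t$ gives $\partial_t\chi\le\frac12\mathbb E\xi^2+o(1)$. With $y=|\partial_h\varphi|$ and $q=\kappa/(1-t-h)$, these imply
$$\tfrac12y^2+q+\kappa\le\tfrac12\min(1,y+q)^2\le\tfrac12y^2+q,$$
which is false.

The maximum is therefore at $t=0$. Evaluate $F-\chi$ at $(t_1,\eta/2)$, and let $\kappa\to0$ and $t_1\to1-\eta$. This yields
$$\mu F(1-\eta,\eta/2)\le\max_{0\le h\le1}\{\Phi(h)+\mu\eta\,h(1-h)\}=\Phi^*+o(\eta). \tag{9}$$
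The last equality holds because, by (6), the maximizing $h$ approaches $\{0,1\}$ as $\eta\to0$.

Now take the full pairing and replace a random fraction $\eta$ of its bonds by anchors, each at a random end. This produces the stage in (9). Given $G$, the expected value of a trial set $U$ is $\operatorname{ex}(U)+\frac\eta2\partial U+O(1)$. By concentration, a.a.s.
$$\operatorname{ex}(U)+\tfrac\eta2\,\partial U\le(\Phi^*+o(\eta))\,n+o(n)\quad\text{for all }U.$$
Choose $\eta$ small, and then $\varepsilon'$ much smaller. Every $U$ in the statement then has $\partial U<\alpha\varepsilon n$, and (7) finishes the proof. ∎

*Proof of Theorem 2*

Suppose first that $m\ge dn-\gamma+2$, so that $s\ge2$. Let $H$ be the backbone of $G$, or of $G$ with any one bond deleted, and let $U$ be its set of sites. It is nonempty with minimum degree at least three, so $|U|>\delta n$ by Lemma 1(a). Theorem 1 gives $f(H)=o(n)$, and so
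$$|E(H)|-d|U|=s(H)-f(H)\ge m-dn-o(n)=(\Phi^*-o(1))n .$$
By Lemma 3, $|U|=n-o(n)$. The same inequality then gives $|E(H)|=m-o(n)$. Hence deleting two random bonds a.a.s. preserves the rank.

Choose independent uniform oriented bonds $v_1v_2$ and $v_3v_4$. A.a.s. their ends are distinct and $v_1v_3,v_2v_4$ are not bonds. In that case form $G'$ by replacing the first two bonds with the last two. Otherwise put $G'=G$. This switching is an involution on graphs with two marked oriented bonds, so $(G,G')$ and $(G',G)$ have the same law. Therefore
$$\mathbb P(\operatorname{rank}G'>\operatorname{rank}G)=\mathbb P(\operatorname{rank}G'<\operatorname{rank}G)=o(1). \tag{10}$$

If the deletions preserve the rank and $v_1,v_3$ are not linked in $G$, the switching raises the rank. So $v_1$ and $v_3$ are a.a.s. linked. Each pair of sites is chosen with probability at least $S^{-2}$. Thus a.a.s. all but $o(n^2)$ pairs are linked.

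By averaging, there are $d$ mutually linked sites such that all but $o(n)$ sites are linked to each of them. Given a motion, subtract a Euclidean motion so that it vanishes on these $d$ sites. It then vanishes on all but $o(n)$ sites, and by Lemma 2 it is zero. So $G$ is rigid.

For the second statement, suppose that $j$ and $j+1$ both have positive probability. Raise four degrees from $j$ to $j+1$, and assign the degrees to the labels at random. By the above, the resulting random graph is a.a.s. rigid even after two random bonds are deleted.

Condition on these bonds having four distinct ends of degree $j+1$. This event has probability bounded below, and on it the deletion restores the original degrees. Each resulting graph has probability proportional to its number of ways to insert two disjoint bonds between sites of degree $j$. That number is the same for all graphs up to a factor $1+o(1)$. Hence $G$ is a.a.s. rigid. ∎

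*The undiluted lattice*

A network is *globally rigid* if its generic bond lengths determine the positions up to congruence.

**Corollary 1.** *A random $z$-regular graph is a.a.s. free of stress if $z<2d$, and a.a.s. rigid if $z\ge2d$. For $d\ge3$ and $z\ge2d$ it is a.a.s. globally rigid.*

The planar case was treated by Jackson, Servatius and Servatius [20].

*Proof.* For $z<2d$, a backbone would have $k>\delta n$ sites and $f\ge k/2$, contrary to Theorem 1.

For $z\ge2d$ we have $\Phi'(x)=z[\mathbb P(\mathrm{Bin}(z-1,x)\ge d)-x]$, which vanishes at $0$ and $1$. The derivative of the probability is proportional to $x^{d-1}(1-x)^{z-1-d}$. So $\Phi''$ has signs $-,+,-$, and (6) holds. Theorem 2 gives rigidity.

Now let $d\ge3$. Given the neighbours of $v$, the graph $G-v$ is uniform with its degrees. It has at least $d(n-1)-d\ge d(n-1)-\gamma+2$ bonds, so it is a.a.s. rigid. By (7), there is a.a.s. a connected set $Q$ of $n-o(n)$ sites $v$ for which $G-v$ is rigid.

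Tanigawa [21, Lemma 4.1] proved the following. If $\deg v\ge d+1$, $G-v$ is rigid, and $G-v$ becomes globally rigid when the neighbours of $v$ are made a clique, then $G$ is globally rigid. Also, deleting a site whose neighbours form a clique preserves global rigidity. It therefore suffices to prove global rigidity after completing the neighbourhood of any $v\in Q$ to a clique. Doing this successively along a spanning tree makes $Q$ a clique.

By Lemma 1(a), each nonempty set disjoint from $Q$ contains a site with at most two neighbours in that set, and so with at least $z-2\ge d+1$ outside it. The remaining sites can thus be attached one at a time by at least $d+1$ bonds. This preserves global rigidity. ∎

### C. Diluted lattices for general $d$ and $z$

*The threshold.* Let $2d<z\le\infty$, and put
$$c_s=\min_{\lambda>0}\frac{\lambda}{\pi(\lambda)},\qquad \Xi_c(\lambda)=\mathbb E(B_\lambda-d)_+-\frac{\lambda^2}{2c}.$$
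Then $\Xi_c'=\pi-\lambda/c$. The function $\pi'$ is strictly unimodal and vanishes at both ends of its range. So for $c>c_s$, $\Xi_c$ first decreases and then increases on $[0,\lambda(c)]$, and $c\pi'(\lambda(c))<1$.

Suppose that $2m/n\to c>c_s$, and write $\lambda=\lambda(c)$. By the theorem of Janson and Luczak [22], $C_m$ has $(\mathbb P(B_\lambda=j)+o(1))n$ sites of each degree $j\ge d+1$, and $(\lambda^2/2c+o(1))n$ bonds, in probability. Hence $X_m/n\to\Xi_c(\lambda)$.

Given its degrees, the core is uniform, because rewiring it does not affect the deletion of the other sites. The bound $\sum_v2^{\deg v}=O(n)$ holds a.a.s. in $G_m$. The limiting degree law of the core has
$$\Phi(x)=\Xi_c(\lambda x)/\mathbb P(B_\lambda\ge d+1),$$
so it is admissible.

The function $c\mapsto\Xi_c(\lambda(c))$ has derivative $\lambda^2/2c^2>0$. It is negative near $c_s$, and positive at $c=z$ (for large $c$ if $z=\infty$). It thus has a unique zero $c_*>c_s$, given by
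$$\mathbb E(B_{\lambda_*}\mid B_{\lambda_*}\ge d+1)=2d,\qquad c_*=\lambda_*/\pi(\lambda_*). \tag{11}$$

**Theorem 3.** *Let $d\ge2$ and $2d<z\le\infty$. Let $\tau$ be the first $m$ for which $C_m$ is nonempty and $X_m\ge0$. Then $2\tau/n\to c_*$ in probability, and the following hold a.a.s.*

*(i) $G_{\tau-1}$ has no rigid subnetwork with more than three sites. $G_\tau$ is free of stress and its core is rigid.*

*(ii) Let $m=\tau$ and $c=c_*$, or let $m$ be deterministic with $2m/n\to c\in[c_*,\infty)$. If $m\ge\tau$, then $\widehat C_m$ is rigid and contains every rigid subnetwork with more than three sites. Moreover*
$$|\widehat C_m|=(P_\infty(c)+o(1))\,n,\qquad f(G_m)=dn-m+X_m . \tag{12}$$

*(iii) If $2m/n\to c<c_*$, no two non-adjacent sites of $G_m$ are linked.*

*Size of the extended core.* Let $c>c_s$. On the limiting tree, call a branch *alive* if it contains an infinite $d$-ary tree rooted at its top site. By (3), the root has $B_\lambda$ alive branches.

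In $G_m$, a site of $\widehat C_m$ with a tree neighbourhood has $d$ branches alive to the depth of that neighbourhood, and a core site has $d+1$. The first fact gives the upper bound on $|\widehat C_m|$ in (12). The second, together with the known core size, shows that in the local limit the core consists exactly of the sites with at least $d+1$ alive branches.

From a root with at least $d$ alive branches, follow the alive branches and stop at sites with more than $d$ alive sub-branches. Those are core sites. The exploration is a branching process of mean
$$d\,\mathbb P(B'_\lambda=d)/\pi(\lambda)=c\pi'(\lambda)<1.$$
It terminates, so the root lies in the extended core. This gives the lower bound. By monotonicity in $m$ and continuity in $c$, the formula also holds for random $m$ with $2m/n\to c$ in probability.

*Rigid subnetworks.* A rigid network on $4$ to $d+2$ sites lacks at most one bond, so Lemma 1(a) excludes it from $G_m$. A larger rigid network has minimum degree at least $d$, and stays rigid when a site of degree $d$ is deleted. So every rigid subnetwork with more than three sites is built from a rigid one of minimum degree at least $d+1$, by adding sites with $d$ bonds each. It therefore lies in $\widehat C_m$.

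If $C_m$ is rigid, then so is $\widehat C_m$, and $s(G_m)=s(C_m)=X_m$. Thus (ii) reduces to rigidity of the core. For $c>c_*$ this is Theorem 2.

*The critical window.* For finite $z$ we use the pairing model and condition on simplicity at the end. Choose $m_1<m_2$, both $(c_*/2+o(1))n$, such that a.a.s. $X_{m_1}<0<X_{m_2}$. The window may be taken to contain any given $m=(c_*/2+o(1))n$.

Call a time $m$ *typical* if the following hold, with $M$ large and $\varepsilon_n\to0$ slowly:

* $C_m$ is simple and its degrees satisfy $\sum2^{D_v}\le Mn$.
* For each $j\ge d+1$, its number of sites of degree at least $j$ is within $\varepsilon_nn$ of $n\,\mathbb P(B_{\lambda_*}\ge j)$.

Cores increase with $m$, so the typical times form an interval. A.a.s. this interval contains the window. Subsection B allows arbitrary convergent degree sequences, so its estimates hold uniformly at typical times, conditionally on the core degrees.

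Always $X_{m+1}\le X_m+1$. Indeed, after the new bond is removed, $C_{m+1}$ reduces to $C_m$ by deleting sites of degree at most $d$. If $m$ and $m+1$ are typical, the two cores differ by $o(n)$ sites. Lemma 2 then gives $X_{m+1}\ge X_m$, unless Lemma 1(b) fails for $C_{m+1}$. The expected number of such failures in the window is $O((m_2-m_1)/n)=o(1)$.

Let $N$ count the typical $m\in(m_1,m_2]$ with $X_m=0$. Let $N'$ count those that also have $X_{m-1}<0$. Between two of the latter $X$ must decrease, so $\mathbb EN'\le1+o(1)$.

Given $G_m$, the last bond inserted is uniform among its bonds. With probability bounded below, conditionally on typical core degrees, it joins two core sites of degree at least $d+2$. In that case $X_{m-1}=X_m-1$. Hence $\mathbb EN=O(\mathbb EN')=O(1)$.

Apply the second part of Theorem 2 at each time. The expected number of times counted by $N$ at which the core is not rigid is $o(1)\,\mathbb EN=o(1)$. The same bound applies to failures of Lemma 3.

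Let $\sigma$ be the first time after $m_1$ with $X_\sigma\ge0$. A.a.s. $X_\sigma=0$, so $C_\sigma$ is rigid, satisfies Lemma 3, and by (2) has no stress. Hence $G_\sigma$ has no stress. Each later core in the window has only $o(n)$ additional sites, so it is rigid by Lemma 2. Here Lemma 1(a) is applied once, to $G_{m_2}$.

Suppose that $G_{\sigma-1}$ had a rigid subnetwork with more than three sites. It would then have one of minimum degree at least $d+1$, on a set $U\subseteq C_{\sigma-1}$ with $|U|>\delta n$ and $\operatorname{ex}(U)\ge-\gamma$. By Lemma 3 for $C_\sigma$, the set $W=C_{\sigma-1}\setminus U$ is small enough for Lemma 2. So $W$ meets at least $d|W|$ bonds of $C_{\sigma-1}$, and $X_{\sigma-1}\ge0$. This is a contradiction.

Finally, a nonempty core before time $\sigma$ with $X\ge0$ would be free of stress, and hence rigid by (2). This has just been excluded. So $\tau=\sigma$ a.a.s., which proves (i) and (ii).

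*Below threshold.* For (iii) we show that adding any one bond to $G_m$ creates no stress. By monotonicity we may assume $c_s<c<c_*$.

If a backbone appeared, its set of sites $U$ would have $|U|>\delta n$ by Lemma 1(a). Theorem 1 would give $\operatorname{ex}(U)\ge-o(n)$. Only $o(n)$ sites are within bounded distance of the added bond, so the local description of the core puts all but $o(n)$ sites of $U$ in $C_m$. Since $\Phi^*=0$, Lemma 3 forces $U$ to contain all but $o(n)$ sites of $C_m$. This contradicts $\Xi_c(\lambda)<0$ and completes the proof of Theorem 3. ∎

**Corollary 2.** *A uniform graph on $n$ sites with minimum degree at least $d+1$ and exactly $dn-\gamma$ bonds is a.a.s. rigid.*

*Proof.* Let $D$ have the core degree law at $c_*$ for $z=\infty$, which is a truncated Poisson law of mean $2d$. The degrees are independent copies of $D$, conditioned on their sum and weighted by the probability that the pairing is simple. By the local limit theorem, the conditioning has probability of order $n^{-1/2}$.

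By Chebyshev's inequality, a fixed deviation in a degree frequency, or in the mean of $2^{D_v}$, has probability $O(1/n)$. The weight is at most one, and it is bounded below when that mean is bounded. The hypotheses of Theorem 2 therefore hold in probability. ∎

*Site dilution.* The occupied sites of a site-diluted $z$-regular pairing form a random pairing with limiting degree law $\mathrm{Bin}(z,p)$. The proofs of (iii), and of (ii) for $c=zp>c_*$, apply with $n$ replaced by the number of occupied sites.

*Two solvable cases.* With $\rho=\lambda_*/(z-\lambda_*)$, Eq. (11) reads
$$\sum_{j=d+1}^z(j-2d)\binom zj\rho^j=0 .$$
For $d=2$ and $z=5$ it gives $\rho=\sqrt{10}$. The threshold is $p_*\approx0.796$ and the jump is $P_\infty\approx0.987$. For $d=3$ and $z=7$ it gives $\rho^3=21\rho+70$, so that $p_*\approx0.857$ and $P_\infty\approx0.999$.

## IV. Mechanism and relation to earlier theories

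*Why one bond suffices.* By Theorem 1, a stressed region needs almost $d$ bonds per site. By Lemma 3, the only regions of the critical core that are dense enough are almost the whole core. Every constraint is therefore independent until the core runs out of internal motions. The bond that removes the last one makes the entire core rigid. This is an extreme form of the cluster collapse proposed in [1].

*The tree with a rigid border.* The threshold of [1] is $c_s$, where (3) first has a positive solution. Without a border, the core appears at $c_s$ but stays floppy until $c_*>c_s$. From $c_*$ on, the tree formula for $P_\infty$ is correct. Since $c_*\pi'(\lambda_*)<1$, the jump carries no square-root singularity. This confirms the picture of [2] for joints in every dimension.

*Constraint counting.* Counting over the whole network misses the transition, as was stressed in [1]. Counting over the core has no error: for any given $m=O(n)$, a.a.s. $s(G_m)=\max(0,X_m)$, read as zero for an empty core. Peled [5] obtained this formula with an error $o(n)$, which cannot distinguish a rigid core from one with a few floppy modes. The switching identity (10) and Lemma 2 remove that error.

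A recent preprint [23] gives a combinatorial characterization of generic rigidity for $d=3$. The proofs above use no such characterization.

## V. Conclusions

1. On diluted random regular graphs with $z>2d$, and on Erdős–Rényi graphs, one bond takes the largest rigid cluster from at most three sites to $(P_\infty(c_*)+o(1))n$ sites.
2. That bond and the exact number of floppy modes are determined by Maxwell's count on the $(d+1)$-core.
3. The giant rigid cluster is exactly the extended core, and below threshold only adjacent sites are linked. Taking $z=\infty$ gives the conjectures of [6] and [5] stated in the Introduction.
4. Corollaries 1 and 2 prove the conjectures of [7] and [10]. For regular graphs the conclusion strengthens to global rigidity.
5. A backbone with few short loops has a vanishing density of floppy modes, whether or not it is random.

These results concern generic joints on locally tree-like graphs. They do not cover the multi-bar body models of [1], or finite-dimensional lattices, where short loops are abundant.

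## References

[1] C. Moukarzel, P. M. Duxbury and P. L. Leath, Phys. Rev. E **55**, 5800 (1997); arXiv:cond-mat/9710121.

[2] P. M. Duxbury, D. J. Jacobs, M. F. Thorpe and C. Moukarzel, Phys. Rev. E **59**, 2084 (1999).

[3] S. P. Kasiviswanathan, C. Moore and L. Theran, *The rigidity transition in random graphs*, SODA 2011; arXiv:1010.3605.

[4] J. Barré, M. Lelarge and D. Mitsche, *On rigidity, orientability, and cores of random graphs with sliders*, Random Struct. Algorithms **52** (2018).

[5] Y. Peled, *On the d-rigidity phase transition in random graphs*, arXiv:2605.25711.

[6] A. Lew, E. Nevo, Y. Peled and O. E. Raz, *Sharp threshold for rigidity of random graphs*, Bull. London Math. Soc. **55** (2023).

[7] M. Krivelevich, A. Lew and P. Michaeli, *Rigid partitions: from high connectivity to random graphs*, arXiv:2311.14451.

[8] M. Krivelevich, A. Lew and P. Michaeli, *Combinatorial sufficient conditions for graph rigidity and applications to random graphs*, arXiv:2602.23713. See also their *Rigidity of expanders and pseudorandom graphs*, arXiv:2608.21058.

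[9] S. Villányi, *Every d(d+1)-connected graph is globally rigid in $\mathbb R^d$*, J. Combin. Theory B (2025).

[10] M. Gruda and Y. Peled, *Asymptotic enumeration of minimally d-rigid graphs*, arXiv:2611.39673.

[11] L. Asimow and B. Roth, *The rigidity of graphs*, Trans. Amer. Math. Soc. **245**, 279 (1978).

[12] C. Bordenave, M. Lelarge and J. Salez, *The rank of diluted random graphs*, Ann. Probab. **39**, 1097 (2011).

[13] R. Connelly, *Generic global rigidity*, Discrete Comput. Geom. **33**, 549 (2005).

[14] J. Salez, *Spectral atoms of unimodular random trees*, J. Eur. Math. Soc. **22**, 345 (2020).

[15] D. Aldous and R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. **12**, 1454 (2007).

[16] S. Janson, *The probability that a random multigraph is simple*, Combin. Probab. Comput. **18**, 205 (2009).

[17] I. Benjamini, G. Kozma and N. Wormald, *The mixing time of the giant component of a random graph*, Random Struct. Algorithms **45**, 383 (2014).

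[18] M. Lelarge, *A new approach to the orientation of random hypergraphs*, SODA 2012; arXiv:1201.5335.

[19] J.-C. Mourrat, *Hamilton–Jacobi equations for mean-field disordered systems*, Ann. H. Lebesgue **4**, 453 (2021).

[20] B. Jackson, B. Servatius and H. Servatius, *The 2-dimensional rigidity of certain families of graphs*, J. Graph Theory **54**, 154 (2007).

[21] S. Tanigawa, *Sufficient conditions for the global rigidity of graphs*, J. Combin. Theory B **113**, 123 (2015).

[22] S. Janson and M. J. Luczak, *A simple solution to the k-core problem*, Random Struct. Algorithms **30**, 50 (2007).

[23] *A proof of Graver's maximality conjecture*, arXiv:2612.32313.
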